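\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\Fp}{\mb F_p}
\newcommand{\cF}{\mathcal F}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\fib}{fib}

\title{$H_\infty$ and $E_\infty$ structures on wedges of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every smooth $p$-adic ring with a lift of Frobenius comes from a flat $E_\infty$ ring over the $p$-complete sphere. Equivalently, every $H_\infty$ structure on a completed wedge of $0$-spheres with smooth $\pi_0$ lifts to an $E_\infty$ structure. At odd primes the lift is unique and functorial up to homotopy, and local complete intersections lift as well. We also give a ring with a lift of Frobenius that does not come from the sphere.
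\end{abstract}

\section{Introduction}

An $H_\infty$ structure is the part of an $E_\infty$ structure that can be expressed in the homotopy category \cite{bmms}. It supplies power operations, and in favorable cases it consists of nothing else: an $H_\infty$ algebra over $H\Fp$ is a graded ring with Dyer-Lashof operations. Such algebraic data need not come from a coherent multiplication. Noel \cite{noel} found the first $H_\infty$ structure that does not lift, and Lawson \cite{lawson} obtained examples over $H\mb F_2$ from Mandell's theorem \cite{mandell} and the solution of the Hopf invariant one problem.

We study the lifting problem over the sphere. Fix a prime $p$, and call a spectrum \emph{flat} if it is the $p$-completion of a wedge of $0$-spheres. Call a $\delta$-ring \emph{flat} if it is $p$-complete and $p$-torsion-free. A flat $\delta$-ring is just such a ring $A$ with an endomorphism $\phi$ lifting the Frobenius of $A/p$, and $\delta(a) = (\phi(a) - a^p)/p$. The Segal conjecture makes $\pi_0$ of a flat $H_\infty$ ring into a flat $\delta$-ring, and we will see that this is an equivalence of categories (Corollary~\ref{cor:hinfty}).

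For flat spectra, then, the lifting problem is a basic question of spectral algebraic geometry: which rings with a lift of Frobenius are defined over the sphere? By a \emph{spherical lift} of $A$ we mean a flat $E_\infty$ ring $R$ with an isomorphism of $\delta$-rings $\pi_0 R \cong A$.

\begin{thm}
\label{thm:main}
Let $A$ be a flat $\delta$-ring such that $A/p$ is of finite type over a perfect field.
\begin{enumerate}
\item If $A/p$ is smooth, then $A$ has a spherical lift.
\item If $p$ is odd and $A/p$ is a local complete intersection, then $A$ has a spherical lift, unique up to equivalence.
\item If $p$ is odd, $\pi_0$ is an equivalence from the homotopy category of flat $E_\infty$ rings with $\pi_0/p$ smooth to the category of flat $\delta$-rings with smooth reduction. For $p \geq 5$ the same holds for local complete intersections.
\end{enumerate}
\end{thm}

These are the cases $e = 0$ and $e = 1$ of a statement with no finiteness hypotheses. We say that a map of spaces is \emph{$c$-connective}, for $c \geq 0$, if its fibers are nonempty and have trivial $\pi_i$ for $i < c$.

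\begin{thm}
\label{thm:general}
Let $A$ be a flat $\delta$-ring such that the cotangent complex $L_{(A/p)/\Fp}$ has projective dimension at most $e$, where $e \geq 0$.
\begin{enumerate}
\item If $e \leq 2p-4$, then $A$ has a spherical lift.
\item If $e \leq 2p-5$, then the lift $R$ is unique up to equivalence, and for every flat $E_\infty$ ring $S$ the map
\[
\Map_{E_\infty}(R,S) \to \Hom_\delta(A,\pi_0 S)
\]
is $(2p-5-e)$-connective.
\end{enumerate}
\end{thm}

For instance, $W(k)[\![u_1,\dots,u_n]\!]$, for $k$ a perfect field, has a spherical lift for every choice of $\phi$. Such lifts serve as bases for relative topological Hochschild homology, as $\mb S[z]$ does in the construction of Breuil-Kisin cohomology in \cite{bms}. Some hypothesis on $A$ is needed.

\begin{thm}
\label{thm:counter}
For every $p$ there is a flat $\delta$-ring $A$, with $A/p$ of finite type over $\Fp$, such that no flat $E_\infty$ ring $R$ has $\pi_0 R/p \cong A/p$.
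\end{thm}

The flat ring spectrum with $\pi_0 = A$ therefore has an $H_\infty$ structure, while its multiplication underlies no $E_\infty$ structure. The existence of such ring spectra is one of the questions raised in \cite{lawson}.

The necessity of a Frobenius lift is known. It comes from the Tate-valued Frobenius \cite{ns,nikolaus,yuan}, and it has been used to show that various rings and schemes do not lift \cite{szafarczyk}. In the other direction, Lurie's spherical Witt vectors \cite[\S 5.2]{ell2} lift $A$ when $A/p$ is perfect, and monoid algebras lift the Frobenius $t \mapsto t^p$. Carmeli, Nikolaus and Yuan \cite{cny} describe maps out of spherical group rings in terms of $\delta$-structures. Stahlhauer \cite{stahlhauer} studied power operations on Moore spectra in global homotopy theory. We know of no earlier result that treats an arbitrary Frobenius lift, even on a polynomial ring in one variable.

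The main step is to lift the free $\delta$-ring on one generator. We build the lift from cells shaped like the symmetric powers $\Sp^{p^j}$ of the sphere spectrum. Although these have cells in arbitrarily high dimensions, the Segal conjecture implies that their stable cohomotopy is connective, and this removes the obstructions both to the construction and to mapping out of it. The connection between symmetric powers and $E_\infty$ cells is familiar from work of Arone and Lesh \cite{al}. The passage from free objects to general ones follows the pattern of Goerss-Hopkins obstruction theory, in the form given by algebraic theories \cite{balderrama}.

We do not know whether the bounds in Theorem~\ref{thm:general} are sharp. In particular, at $p=2$ we prove neither uniqueness in the smooth case nor existence for complete intersections.

\section{Stable cohomotopy}

We work with $\infty$-categories. All spectra, smash products and colimits of spectra are implicitly $p$-completed. We identify discrete rings with Eilenberg-Mac Lane spectra, write $H_*$ for mod-$p$ homology, and put $DY = F(Y,\mb S)$. A bounded below spectrum is flat exactly when its homology is concentrated in degree $0$. The functor $\pi_0$ identifies the homotopy category of flat spectra with the category of torsion-free $p$-complete abelian groups.

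\begin{lem}
\label{lem:coeff}
Suppose $Y$ is bounded below and of finite type, and that every $\pi_i F(Y,\mb S/p)$ is finite. Then $DY \wedge M \to F(Y,M)$ is an equivalence for all flat $M$.
\end{lem}

\begin{proof}
We may check this mod $p$, where $M$ becomes a wedge of copies of $\mb S/p$. Let $Y_n$ be the skeleta of $Y$. The groups $\pi_i F(Y_n,\mb S/p)$ are finite, and so is their limit over $n$. Hence they form a tower that is pro-isomorphic to a constant one. The same is then true of any direct sum of copies of this tower, and the Milnor sequence gives the result.
\end{proof}

For a finite $p$-group $G$, the Segal conjecture \cite{agm,carlsson} provides an equivalence
\begin{equation}
\label{eq:segal}
\bigvee_{(K)} \Sigma^\infty_+ B(N_G K/K) \to D(BG_+),
\end{equation}
indexed by conjugacy classes of subgroups and compatible up to homotopy with automorphisms of $G$. On $\pi_0$ it identifies $\mb S^0(BG)$ with $\mb Z_p \otimes A(G)$, where $A(G)$ is the Burnside ring. Thus Lemma~\ref{lem:coeff} applies to $BG_+$ and its retracts. It also applies to $H\mb Z$, because $F(H\Fp,\mb S) = 0$ \cite{lin}. So $F(H\mb Z,M) = 0$ for flat $M$.

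Let $\Sp^m$ be the $m$th symmetric power of the sphere spectrum, so that $\Sp^1 = \mb S$ and the colimit over $m$ is $H\mb Z$. We recall the following facts.
\begin{itemize}
\item The quotient $\Sp^m/\Sp^{m-1}$ is trivial unless $m = p^k$. In that case it is denoted $\Sigma^k L(k)$, and it is $(2p^k-2)$-connective. For $m \geq p$ the operation $P^1$ (meaning $Sq^2$ if $p=2$) is nonzero on $H^0(\Sp^m)$ \cite{nakaoka}.
\item The summand $B(k)$ of $\Sigma^\infty_+ B(\mb Z/p)^k$ associated to the Steinberg module $\St_k$ of $GL_k(\Fp)$ is $L(k) \vee L(k-1)$, where $L(-1) = 0$ \cite{mp}.
\end{itemize}

\begin{prop}
\label{prop:connective}
For flat $M$ and $j \geq 0$, the spectrum $F(\Sp^{p^j},M)$ is $(2p^j - 2j - 2)$-connective.
\end{prop}

This number is never negative. It is at least $2p-4$ for $j \geq 1$, and it tends to infinity with $j$.

\begin{proof}
Let $V = \Fp^k$. The module $\St_k$ is irreducible, projective and self-dual, so \eqref{eq:segal} gives
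\[
H_* DB(k) \cong \Hom_{GL(V)}\Big(\St_k, \bigoplus_{W \subset V} H_* B(V/W)\Big).
\]
The restriction of $\St_k$ to the stabilizer of an $r$-dimensional subspace is induced from the module $\St_r \otimes \St_{k-r}$ for the Levi subgroup \cite{reeder}. By Frobenius reciprocity, the subspaces of dimension $r$ contribute
\[
\Hom_{GL_r}(\St_r,\Fp) \otimes H_* B(k-r).
\]
The first factor is $\Fp$ for $r \leq 1$ and zero otherwise. Therefore $DL(k) \vee DL(k-1)$ has the same Poincar\'e series as $B(k) \vee B(k-1)$. By induction on $k$, the connective spectrum $DL(k)$ has the same Poincar\'e series as $L(k) \vee L(k-1)$.

It follows from Lemma~\ref{lem:coeff} that $F(\Sigma^k L(k),M)$ is $(2p^{k-1} - 2k - 1)$-connective for $k \geq 1$. This bound is nondecreasing in $k$ and unbounded. Hence $F(H\mb Z/\Sp^{p^j},M)$, which is the limit of a tower with these layers for $k > j$, is $(2p^j - 2j - 3)$-connective. Since $F(H\mb Z,M) = 0$, its suspension is $F(\Sp^{p^j},M)$.
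\end{proof}

\section{$H_\infty$ structures on flat spectra}

Write $\mb P$ for the free $E_\infty$ ring monad. An $H_\infty$ ring is an algebra for the induced monad on the homotopy category.

For $M$ flat and $G$ a finite $p$-group, we have $M^0(BG) = \pi_0 M \otimes A(G)$. Counting the fixed points of a subgroup $K$ gives a map
\[
\chi_K\colon M^0(BG) \to \pi_0 M.
\]
These maps are jointly injective, and $\chi_G$ annihilates transfers from proper subgroups.

If $M$ is an $H_\infty$ ring, its power operations give norms $N_K^G\colon M^0(BK) \to M^0(BG)$. They are multiplicative and transitive, and they satisfy the double coset formula. When $K$ is normal of index $p$, the norm is additive modulo transfers from $K$. (These are the standard properties of power operations \cite[VIII.1]{bmms}.) Therefore
\[
\phi = \chi_{C_p} \circ N_1^{C_p}
\]
is a ring endomorphism of $\pi_0 M$. It lifts Frobenius, because $\chi_{C_p} \equiv \chi_1$ mod $p$ and $\chi_1 N_1^{C_p}(a) = a^p$. This is the $\delta$-structure on $\pi_0 M$.

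\begin{prop}
\label{prop:faithful}
A map of spectra $f\colon M \to M'$ between flat $H_\infty$ rings is an $H_\infty$ map if and only if $\pi_0 f$ is a map of $\delta$-rings.
\end{prop}

\begin{proof}
Necessity is clear. Suppose $\pi_0 f$ is a map of $\delta$-rings, so that in particular $f$ is a map of ring spectra. We claim that $f$ commutes with the norms between $p$-groups.

By transitivity we may assume that $K$ has index $p$ in $G$. By the double coset formula and induction on the order of $G$, it suffices to check the claim after applying $\chi_G$. The map
\[
\chi_G N_K^G\colon \pi_0 M \otimes A(K) \to \pi_0 M
\]
is a ring homomorphism. On the first factor it is $\phi$, since there the norm is inflated from $G/K$. On the second factor it is computed in the sphere. So it commutes with $f$.

The total power $P_n(a) \in M^0(B\Sigma_n)$ of $a \in \pi_0 M$ is detected on a Sylow subgroup, where it is a product of norms. Hence $f$ commutes with each $P_n$. Finally, choose a wedge decomposition of $M$, with basis elements $a_i$. Then $\mb P(M)$ is a wedge of spectra $\Sigma^\infty_+ B(\Sigma_{n_1} \times \dots \times \Sigma_{n_r})$, on which the structure map is an external product of classes $P_{n_i}(a_i)$. The result follows.
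\end{proof}

\section{The free $\delta$-ring}

The free $\delta$-ring on $x$ is the polynomial ring $\mb Z\{x\} = \mb Z[x,\delta x,\delta^2 x,\dots]$ \cite[\S 2]{prisms}. Our goal in this section is the following.

\begin{thm}
\label{thm:free}
The $p$-completion of $\mb Z\{x\}$ has a spherical lift $\cF$ such that, for every flat $E_\infty$ ring $S$, evaluation on $x$ gives a $(2p-4)$-connective map
\[
\Map_{E_\infty}(\cF,S) \to \pi_0 S.
\]
\end{thm}

We construct $\cF$ as an $E_\infty$ ring in $\mb N$-graded spectra, and refer to the grading as \emph{weight}. A graded ring $R$ is \emph{connected} if $R_0 = \mb S$. For an augmented algebra $R$, write $I(R)$ for the augmentation ideal and $I(R) \to Q(R)$ for the map to the derived indecomposables, that is, to topological Andr\'e-Quillen homology. The functor $Q$ preserves colimits and commutes with base change. It is the linearization of $X \mapsto I(X \odot R)$, where $\odot$ is the tensor of an augmented algebra with a pointed space \cite{bm}.

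Given a connected $R$ and a map $Z \to R_m$ with $m > 0$, we \emph{attach a cone on $Z$} by forming $R \wedge_{\mb P(Z)} \mb S$. This changes neither $R$ nor $Q(R)$ in weights less than $m$. It replaces $R_m$ and $Q(R)_m$ by the cofibers of the maps from $Z$, and it does not change $Q(R)$ in higher weights.

\begin{lem}
\label{lem:square}
If a map $R \to R'$ of connected graded rings, or of connected graded $\Fp$-algebras, is an equivalence in weights less than $m$, then
\[
\xymatrix{
R_m \ar[r] \ar[d] & R'_m \ar[d] \\
Q(R)_m \ar[r] & Q(R')_m
}
\]
is a pushout.
\end{lem}

\begin{proof}
Attach to $R$ a cone on the fiber of $R_m \to R'_m$. The result maps to $R'$ by an equivalence in weights at most $m$, and hence by an equivalence on $Q$ in those weights.
\end{proof}

We will compare with the monoid algebra $T = \mb S[u,t]$, where $u$ and $t$ have weight $1$. We always regard $T$ as an augmented $\mb S[u]$-algebra, via $t \mapsto u$, and form $I(T)$ and $Q(T)$ accordingly. Put $s = t-u \in \pi_0 I(T)_1$.

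\begin{lem}
\label{lem:sp}
We have $Q(T)_m \simeq \Sp^m$ and $Q(\mb S[t])_m \simeq \Sp^m/\Sp^{m-1}$.
\end{lem}

\begin{proof}
For a pointed set $X$, the ring $X \odot T$ is the monoid algebra of the free commutative monoid on $X$, with $u$ as the basepoint. By geometric realization, $I(X \odot T)_m = \Sigma^\infty \Sp^m(X)$ for every pointed simplicial set $X$, and $u$ acts by the usual inclusions. Linearizing gives the first statement. The second follows by base change along $u \mapsto 0$.
\end{proof}

In particular, $V = \pi_* Q(\Fp[s])$ is the sum of the groups $V_k = H_*(\Sigma^k L(k))$, with $V_k$ in weight $p^k$. The group $V_0$ is $\Fp$ in degree $0$, and the others lie in degrees at least $2$. Let $P(j) = \Fp[\theta_0,\dots,\theta_j]$, with $\theta_i$ in weight $p^i$. Then $Q(P(j))$ is concentrated in weights that are powers of $p$.

\begin{lem}
\label{lem:homology}
Let $g\colon P(j) \to \Fp[u,t]$ be a graded ring map with
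\[
g(\theta_i) \equiv \lambda_i u^{p^i-1} s \pmod{s^2}, \qquad \lambda_i \in \Fp^\times.
\]
For $m = p^{j+1}$, the induced map $\pi_* Q(P(j))_m \to H_* \Sp^m$ is an isomorphism onto the classes of positive degree.
\end{lem}

\begin{proof}
The source is $V_{j+1} \oplus \dots \oplus V_1$, where $\theta_i$ contributes $V_{j+1-i}$. Since $\Fp \wedge T = \Fp[u][s]$, we have $H_* Q(T) = \Fp[u] \otimes V$. Setting $u = 1$ thus identifies $H_* \Sp^m$ with $V_0 \oplus \dots \oplus V_{j+1} \subset V$. It now suffices to show that an ungraded ring map $\Fp[s] \to \Fp[s]$, sending $s$ to $\lambda s$ plus higher terms, acts on $V$ as multiplication by $\lambda$.

An element $y$ of the augmentation ideal of a discrete algebra $C$ induces a map $[y]\colon V \to \pi_* Q(C)$, and $[0] = 0$. For $C = \Fp[y_1,y_2]$ the target is $V \oplus V$, with projections given by setting one variable to zero. Hence $[y_1+y_2] = [y_1]+[y_2]$ and $[y_1y_2] = 0$. By naturality these identities hold for all pairs of elements, which proves the claim.
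\end{proof}

\begin{prop}
\label{prop:cells}
There is a sequence $G(0) \to G(1) \to \cdots$ of connective, connected graded $E_\infty$ rings with the following properties.
\begin{enumerate}
\item $G(0)$ is free on a class $\theta_0$ of degree $0$ and weight $1$. For $j \geq 1$, $G(j)$ is obtained from $G(j-1)$ by attaching a cone on $\Sigma^{-1}\Sp^{p^j}$ in weight $p^j$.
\item $G(j)$ is flat in weights at most $p^j$, and $H_0 G(j) = P(j)$.
\item There are compatible maps of nonunital graded $E_\infty$ rings $g\colon I(G(j)) \to I(T)$, with $g(\theta_0) = s$, whose effect on $H_0$ is as in Lemma~\ref{lem:homology}.
\end{enumerate}
\end{prop}

\begin{proof}
The case $j=0$ is clear. Suppose $G = G(j)$ has been constructed, and let $m = p^{j+1}$. By (1), $Q(G)$ vanishes in weights greater than $p^j$. The truncation $\Fp \wedge G \to P(j)$ is an equivalence in weights at most $p^j$, and $Q(P(j))$ vanishes in weights strictly between $p^j$ and $m$. By Lemma~\ref{lem:square}, the truncation is an equivalence in all weights less than $m$. Thus $G$ is flat in those weights.

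We next determine $G_m$. Let $Y$ be the fiber of $\mb S \to \Sp^m$, which is $1$-connective. Since $I(T)_m$ is flat, the map $I(T)_m \to Q(T)_m = \Sp^m$ factors through the bottom cell. As $Q(G)_m = 0$, the map $g$ gives
\[
\gamma\colon G_m = \fib(G_m \to Q(G)_m) \to \fib(I(T)_m \to \Sp^m) \to Y.
\]
Because $\Fp \wedge I(T)$ is discrete, $\Fp \wedge g$ factors through $I(P(j))$. Lemma~\ref{lem:square} identifies $\Fp \wedge G_m$ with the fiber of $P(j)_m \to Q(P(j))_m$. So for $q > 0$ the map $H_q(\gamma)$ is
\[
\pi_{q+1} Q(P(j))_m \to H_{q+1} \Sp^m,
\]
which is an isomorphism by Lemma~\ref{lem:homology}. It follows that the fiber $M$ of $\gamma$ is flat.

By Proposition~\ref{prop:connective} and the cofiber sequence $F(\Sp^m,M) \to M \to F(Y,M)$, the spectrum $F(Y,M)$ is connective. Hence $[Y,\Sigma M] = 0$, and $G_m \simeq M \vee Y$. Define $G(j+1)$ by attaching a cone along
\[
\Sigma^{-1}\Sp^m \to Y \subset G_m.
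\]
Its weight $m$ part is $M \vee \mb S$, which is flat. The attaching map is null on the bottom cell. We can therefore form $G(j+1)$ by first adjoining a free generator $\theta_{j+1}$ of degree $0$ and then attaching a cone on $Y$. This shows that $G(j+1)$ is connective and satisfies (2).

The obstruction to extending $g$ lies in $\pi_{-1} F(\Sp^m, I(T)_m)$, which vanishes by Proposition~\ref{prop:connective}. Choose an extension. It induces a map
\[
h\colon \Sp^m = Q(G(j+1))_m \to Q(T)_m = \Sp^m,
\]
which on $H_0$ sends $\theta_{j+1}$ to $\lambda_{j+1}$ times the generator. The homology of the source is $\pi_* Q(P(j+1))_m$, which contains $\pi_* Q(P(j))_m$. By Lemma~\ref{lem:homology}, $h$ is surjective on homology in positive degrees. Since $P^1$ is nonzero on $H^0(\Sp^m)$, the map $h$ must be nonzero on $H^0$. Thus $\lambda_{j+1} \neq 0$, which proves (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
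Let $\cF$ be the colimit of the $G(j)$, with the grading forgotten, and let $x = \theta_0$. It is flat, and $\pi_0 \cF/p = \Fp[\theta_0,\theta_1,\dots]$. The $p$th power operation multiplies weights by $p$, so $\delta^i x$ has weight $p^i$.

Setting $u=1$ in $g$ gives an $E_\infty$ map $\cF \to \mb S[t]$ that takes $x$ to $s = t-1$ and takes every $\theta_i$ into the ideal $(s)$. In $\pi_0 \mb S[t]$ we have $\phi(t) = t^p$, so $\phi(s) \equiv ps$ mod $s^2$, and $\delta$ acts as the identity on $(s)/(s^2)$. Hence $\delta^i x$ maps to $s$ mod $s^2$, and so it is indecomposable mod $p$. The elements $\delta^i x$ are therefore polynomial generators mod $p$, and $\pi_0 \cF$ is the completion of $\mb Z\{x\}$.

Now $\Map(\cF,S)$ is the limit of the spaces $\Map(G(j),S)$. The first of these is $\Omega^\infty S$, whose map to $\pi_0 S$ is $(2p-3)$-connective. For $j \geq 1$ there is a fiber sequence
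\[
\Map(G(j),S) \to \Map(G(j-1),S) \to \Omega^\infty \Sigma F(\Sp^{p^j},S).
\]
By Proposition~\ref{prop:connective}, the first map here is $(2p-4)$-connective, and its connectivity tends to infinity with $j$. The theorem follows.
\end{proof}

Coproducts of copies of $\cF$ lift all completed free $\delta$-rings, and every $\delta$-map from one of these to $\pi_0$ of a flat $E_\infty$ ring is realized by an $E_\infty$ map.

\begin{cor}
\label{cor:hinfty}
The functor $\pi_0$ is an equivalence from flat $H_\infty$ rings to flat $\delta$-rings.
\end{cor}

\begin{proof}
It is fully faithful by Proposition~\ref{prop:faithful}. Given a flat $\delta$-ring $A$, let $M$ be the flat spectrum with $\pi_0 M = A$. Choose coproducts $R$ and $R'$ of copies of $\cF$, with surjective $\delta$-maps $\pi_0 R \to A$ and $\pi_0 R' \to \pi_0 R \times_A \pi_0 R$. Realize the two projections by $E_\infty$ maps $d_0,d_1\colon R' \to R$. In the homotopy category of spectra we then have $q\colon R \to M$ with $qd_0 = qd_1$, a section $\sigma$ of $q$, and a map $h\colon R \to R'$ with $d_0 h = 1$ and $d_1 h = \sigma q$.

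If $\xi$ and $\xi'$ are the structure maps of $R$ and $R'$, then
\[
q\,\xi\,\mb P(\sigma q) = q\,d_1\,\xi'\,\mb P(h) = q\,d_0\,\xi'\,\mb P(h) = q\,\xi.
\]
So $q\,\xi\,\mb P(\sigma)\colon \mb P(M) \to M$ is compatible with $\xi$ under $q$. It satisfies the axioms of an $H_\infty$ structure because $q$ is a split epimorphism, and it induces the given $\delta$-structure because $\pi_0 q$ is surjective.
\end{proof}

\section{Lifting $\delta$-rings}

Let $\mathcal D$ be the category of finitely generated free $\delta$-rings. Its sifted cocompletion $\mathcal P_\Sigma(\mathcal D)$ is the $\infty$-category of animated (that is, simplicial) $\delta$-rings. Colimits there are computed on underlying animated rings. An \emph{$i$-cell} is attached by a pushout along $S^{i-1} \otimes \mb Z\{x\} \to D^i \otimes \mb Z\{x\}$. We say that $B$ has \emph{dimension at most $d$} if it is built from $\mb Z$ by attaching cells of dimensions $0,1,\dots,d$ in turn.

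We will use the Hurewicz theorem for the cotangent complex, both for animated rings \cite[\S 25.3.6]{sag} and for connective $E_\infty$ rings \cite[\S 7.4.3]{ha}. If $B \to C$ has $i$-connective fiber $J$, with $i \geq 0$, then $L_{C/B}$ is $(i+1)$-connective and $\pi_i J \to \pi_{i+1} L_{C/B}$ is surjective. A map that is an isomorphism on $\pi_0$ and has $L_{C/B} = 0$ is an equivalence.

Throughout this section $A$ is a flat $\delta$-ring and $\bar A = A/p$.

\begin{lem}
\label{lem:approx}
If $L_{\bar A/\Fp}$ has projective dimension at most $e$, then there is an animated $\delta$-ring $B$ of dimension at most $e+1$, with a map $B \to A$ that is surjective on $\pi_0$ and satisfies $\bar A \otimes_A L_{A/B} = 0$.
\end{lem}

\begin{proof}
Let $\Lambda = \bigoplus_{i \geq 0} \bar A F^i$ be the twisted polynomial ring with $Fa = a^p F$. For a free $\delta$-ring $B$ over $A$, the operator $d\phi/p$ makes $\bar A \otimes_B \Omega_B$ into a left $\Lambda$-module. The formula $F(dy) = y^{p-1}dy + d(\delta y)$ shows that this module is free on the differentials of the $\delta$-generators. Extending by sifted colimits, we get a colimit-preserving functor
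\[
\Omega(B) = \bar A \otimes_B L_{B/\mb Z}
\]
from animated $\delta$-rings over $A$ to complexes of $\Lambda$-modules. Each $i$-cell of $B$ contributes a copy of $\Sigma^i \Lambda$.

The ring $\Lambda$ is the tensor algebra of the bimodule $\bar A F$, which is free as a left module. So any complex $N$ of $\Lambda$-modules lies in a cofiber sequence
\[
\Lambda \otimes_{\bar A} \mathrm{Frob}^* N \to \Lambda \otimes_{\bar A} N \to N,
\]
with all functors derived. Thus $\Omega(A) = L_{\bar A/\Fp}$ has projective dimension at most $e+1$ over $\Lambda$.

By killing homotopy groups as usual, choose $B' \to A$ with $B'$ of dimension at most $e$ and with $e$-connective fiber $J$. The cofiber $K = \bar A \otimes_A L_{A/B'}$ of $\Omega(B') \to \Omega(A)$ is $(e+1)$-connective and has projective dimension at most $e+1$. It is therefore the $(e+1)$-fold suspension of a projective $\Lambda$-module. Adding trivially attached $e$-cells to $B'$ adds a free summand to this module, so by the Eilenberg swindle we may assume that it is free. Lift a basis along the surjection $\pi_e J \to \pi_{e+1} K$, and attach $(e+1)$-cells along the lifts. The result $B$ has $\Omega(B) \simeq \Omega(A)$.
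\end{proof}

\begin{lem}
\label{lem:lift}
Let $B$ be an animated $\delta$-ring of dimension at most $d \leq 2p-3$. There is a connective $E_\infty$ ring $R'$ with $\mb Z \wedge R' \simeq B^\wedge_p$ such that, for every flat $E_\infty$ ring $S$, restriction along $\pi_0 B \to \pi_0 R'$ defines a map
\[
\Map_{E_\infty}(R',S) \to \Hom_\delta(\pi_0 B,\pi_0 S).
\]
If $d \leq 2p-4$, this map is $(2p-4-d)$-connective.
\end{lem}

\begin{proof}
Put $c = 2p-4$. Let $\mathcal E$ be the $\infty$-category whose objects are the smash powers $\cF^{\wedge n}$, and whose morphisms are the $E_\infty$ maps that preserve the uncompleted subrings $\mb Z\{x_1,\dots,x_n\}$ of $\pi_0$. It has finite coproducts. These are preserved by the functor $\mathcal E \to \mathcal D$ and by the inclusion into $E_\infty$ rings. By \cite[5.5.8.15]{htt} we obtain colimit-preserving functors
\[
\tau\colon \mathcal P_\Sigma(\mathcal E) \to \mathcal P_\Sigma(\mathcal D),
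\qquad
\rho\colon \mathcal P_\Sigma(\mathcal E) \to \{\text{connective $E_\infty$ rings}\}.
\]
There is a natural equivalence $\mb Z \wedge \rho X \simeq (\tau X)^\wedge_p$, since both sides preserve sifted colimits, and on $\mathcal E$ they are discrete and naturally isomorphic.

By Theorem~\ref{thm:free}, the map from $\Map(\cF,X)$ to the underlying space of $\tau X$ is $c$-connective for $X \in \mathcal E$. Both spaces commute with sifted colimits in $X$, and $c$-connective maps are closed under colimits. So the map is $c$-connective for every $X$. A map from $S^{i-1}$ lifts through a $c$-connective map when $i-1 \leq c$. We can therefore lift the attaching maps of $B$ in order of dimension. This produces an object $X$ with $\tau X \simeq B$, built by pushouts along $S^{i-1} \otimes \cF \to D^i \otimes \cF$ with $i \leq d$. Put $R' = \rho X$.

Restriction gives a natural transformation
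\[
\Map_{E_\infty}(\rho X,S) \to \Hom_\delta(\pi_0 \tau X,\pi_0 S).
\]
Indeed, the restricted ring map commutes with $\delta$ when $X \in \mathcal E$, and hence in general by passage to sifted colimits. Both sides take colimits in $X$ to limits, and for $X = \cF$ the map is $c$-connective by Theorem~\ref{thm:free}. The space of extensions over an $i$-cell, lying above a prescribed $\delta$-map, is thus a space of extensions from $S^{i-1}$ to $D^i$ of a map to a $c$-connective space. It is $(c-i)$-connective, and the last assertion follows by induction over the skeleta.
\end{proof}

The final step is an analogue of Quillen's plus construction.

\begin{lem}
\label{lem:plus}
Let $R'$ be a connective $E_\infty$ ring with a map $R' \to A$ that is surjective on $\pi_0$. Suppose that the $E_\infty$ cotangent complex of $\Fp \wedge R' \to \bar A$ vanishes. Then the map factors through a flat $E_\infty$ ring $R$ with $\pi_0 R = A$. For flat $S$, the space $\Map_{E_\infty}(R,S)$ is the union of those components of $\Map_{E_\infty}(R',S)$ on which $\pi_0 R' \to \pi_0 S$ factors through $A$.
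\end{lem}

\begin{proof}
For an $E_\infty$ ring $N$ over $A$, write $L(N)$ for the cotangent complex of $\Fp \wedge N \to \bar A$. Attach ordinary $E_\infty$ $1$-cells to $R'$ to kill the kernel of $\pi_0 R' \to A$. The result $R''$ has $\pi_0 R'' = A$. Since $L(R') = 0$, the module $L(R'')$ is the double suspension of a free $\bar A$-module. The maps
\[
\pi_1 R'' \to H_1 R'' \to \pi_2 L(R'')
\]
are surjective, the first because $\pi_0 R''$ is torsion-free. Attach $2$-cells along lifts of a basis to obtain $R$. Then $\pi_0 R = A$ and $L(R) = 0$, so $\Fp \wedge R \simeq \bar A$ and $R$ is flat.

Suppose that $R' \to S$ kills the kernel of $\pi_0 R' \to A$. After smashing with $\Fp$, the map $S \to S \wedge_{R'} R$ is an isomorphism on $\pi_0$ and has trivial cotangent complex. It is therefore an equivalence, and the space of extensions to $R$ is contractible. If the kernel is not killed, that space is empty.
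\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Choose $B \to A$ by Lemma~\ref{lem:approx}, and then $R'$ by Lemma~\ref{lem:lift} with $d = e+1$. We obtain a map $R' \to B^\wedge_p \to A$ that is surjective on $\pi_0$. Let $\bar B = \Fp \otimes_{\mb Z} B \simeq \Fp \wedge R'$. The multiplication $\bar A \otimes_{\bar B} \bar A \to \bar A$ is an isomorphism on $\pi_0$, and its algebraic cotangent complex is $\Sigma L_{\bar A/\bar B} = 0$. So it is an equivalence. The same formula for $E_\infty$ rings now shows that the $E_\infty$ cotangent complex of $\bar B \to \bar A$ vanishes.

Lemma~\ref{lem:plus} supplies a flat $R$ with $\pi_0 R = A$ as a ring. The surjection $\pi_0 B \to A$ is a $\delta$-map for the given $\delta$-structure on $A$, and by Lemma~\ref{lem:lift} it is also one for the structure coming from $R$. The two structures therefore agree, which proves (1).

A ring map from $\pi_0 R' = \pi_0(B^\wedge_p)$ to $\pi_0 S$ is determined by its restriction to $\pi_0 B$. So by Lemma~\ref{lem:plus}, the map in (2) is the pullback of the map in Lemma~\ref{lem:lift} along
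\[
\Hom_\delta(A,\pi_0 S) \subset \Hom_\delta(\pi_0 B,\pi_0 S).
\]
It is thus $(2p-5-e)$-connective. In particular, if $S$ is another lift of $A$, then the identity of $A$ is realized by a map $R \to S$, and this map is an equivalence.
\end{proof}

Over a perfect field, a smooth algebra has $e=0$ and a local complete intersection has $e \leq 1$. A $1$-connective map is a bijection on components, so Theorem~\ref{thm:main} follows.

\section{A $\delta$-ring that does not lift}

Every $E_\infty$ ring $R$ has a natural Tate-valued Frobenius $\varphi\colon R \to R^{tC_p}$, which is a map of $E_\infty$ rings \cite[IV.1]{ns}. If $R$ is flat, the canonical map $R \to R^{tC_p}$ is an equivalence, by Lemma~\ref{lem:coeff} and the Segal conjecture for $C_p$. So $\varphi$ defines an endomorphism $\Phi$ of $R$. Comparison with the discrete ring $\pi_0 R/p$ shows that $\Fp \wedge \Phi$ is the Frobenius of that ring.

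\begin{prop}
\label{prop:obstruction}
Let $R$ be a flat $E_\infty$ ring and $U$ a quasi-compact open subscheme of $\operatorname{Spec}(\pi_0 R/p)$. If $v \in H^2(U,\mathcal O)$ is annihilated by Frobenius, then $v^p = 0$.
\end{prop}

\begin{proof}
Choose $f_0,\dots,f_n \in \pi_0 R$ whose nonvanishing loci have union $U$. For a nonempty subset $\alpha \subset \{0,\dots,n\}$, let $R_\alpha$ be the flat ring obtained by inverting the $f_i$ with $i \in \alpha$. Let $N$ be the limit of the $R_\alpha$, and put $C = \Fp \wedge N$. Since the limit is finite, $\pi_{-*} C = H^*(U,\mathcal O)$ and $N \simeq N^{tC_p}$. The resulting endomorphism $\Phi$ of $N$ is the limit of those of the $R_\alpha$. So $\Fp \wedge \Phi$ acts on $\pi_{-*}C$ as Frobenius.

The ring $C$ is the coproduct of $\Fp$ and $N$. By naturality, $\varphi\colon C \to C^{tC_p}$ factors through $\Fp \wedge \Phi$, and hence $\varphi(v) = 0$. On the other hand, $\varphi(v)$ is, up to a unit, the image of the total power $P(v) \in \pi_{-2p} C^{hC_p}$ \cite[IV.1]{ns}. The map $\pi_* C^{hC_p} \to \pi_* C^{tC_p}$ is injective, because $C$ is an $\Fp$-module with trivial action. So $P(v) = 0$, and restriction to the trivial group gives $v^p = 0$.
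\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Let $M^\bullet$ be the cosimplicial $\mb Z_p$-module whose normalization is $\mb Z_p$ in degree $2$, and let $\Gamma(M^\bullet)$ be its levelwise divided power algebra. This is the graded dual of the twofold bar construction on $\mb Z_p[y]$. The homotopy of that bar construction is a divided power algebra on a primitive class of degree $2$ \cite{cartan}. Hence the cohomology of $\Gamma(M^\bullet)/p$ is a polynomial ring $\Fp[v]$, where $v^i$ has degree $2i$ and comes from $\Gamma^i$.

Put $C^\bullet = \Gamma(M^\bullet)/\Gamma^{>p}(M^\bullet)$. It is levelwise free of finite rank, and $v^p$ is still nonzero in $H^{2p}(C^\bullet/p)$. An element $a$ of the augmentation ideal satisfies $a^p = p!\,\gamma_p(a)$. So the augmentation $\epsilon\colon C^\bullet \to \mb Z_p \subset C^\bullet$ lifts Frobenius, and Frobenius annihilates $v$.

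Let $n = 2p$. The coface maps make $C(\alpha) = C^{|\alpha|-1}$ a functor of subsets $\alpha \subset \{0,\dots,n\}$, where $C(\emptyset) = \mb Z_p$. Let $A$ be the $p$-completion of the multigraded ring
\[
\bigoplus_{w \in \mb N^{n+1}} C(\operatorname{supp} w)\, f_0^{w_0} \cdots f_n^{w_n},
\]
with multiplication induced by the maps $C(\alpha) \to C(\alpha \cup \beta)$. The formula $\phi(af^w) = \epsilon(a) f^{pw}$ makes $A$ a flat $\delta$-ring. The ring $A/p$ is a finite module over $\Fp[f_0,\dots,f_n]$.

Let $U \subset \operatorname{Spec}(A/p)$ be the union of the nonvanishing loci of the $f_i$. After inverting the $f_i$ with $i \in \alpha$, the part of $A/p$ in multidegree zero is $C(\alpha)/p$. The multidegree zero part of $R\Gamma(U,\mathcal O)$ is therefore the limit of these rings over nonempty $\alpha$, which is $\operatorname{Tot}_n(C^\bullet/p)$. The map $\operatorname{Tot} \to \operatorname{Tot}_n$ is injective on cohomology in degrees at most $n$. So $v$ gives a class in $H^2(U,\mathcal O)$ that is annihilated by Frobenius and has nonzero $p$th power. By Proposition~\ref{prop:obstruction}, $A/p$ is not $\pi_0 R/p$ for any flat $E_\infty$ ring $R$.
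\end{proof}

\begin{thebibliography}{99}

\bibitem{agm} J.~F. Adams, J.~H. Gunawardena and H.~Miller, \emph{The Segal conjecture for elementary abelian $p$-groups}, Topology 24 (1985).

\bibitem{al} G.~Arone and K.~Lesh, \emph{Filtered spectra arising from permutative categories}, J. Reine Angew. Math. 604 (2007).

\bibitem{balderrama} W.~Balderrama, \emph{Deformations of homotopy theories via algebraic theories}, preprint (2021).

\bibitem{bm} M.~Basterra and M.~A. Mandell, \emph{Homology and cohomology of $E_\infty$ ring spectra}, Math. Z. 249 (2005).

\bibitem{bms} B.~Bhatt, M.~Morrow and P.~Scholze, \emph{Topological Hochschild homology and integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 129 (2019).

\bibitem{prisms} B.~Bhatt and P.~Scholze, \emph{Prisms and prismatic cohomology}, Ann. of Math. 196 (2022).

\bibitem{bmms} R.~R. Bruner, J.~P. May, J.~E. McClure and M.~Steinberger, \emph{$H_\infty$ ring spectra and their applications}, Lecture Notes in Math. 1176, Springer, 1986.

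\bibitem{carlsson} G.~Carlsson, \emph{Equivariant stable homotopy and Segal's Burnside ring conjecture}, Ann. of Math. 120 (1984).

\bibitem{cny} S.~Carmeli, T.~Nikolaus and A.~Yuan, \emph{Maps between spherical group rings}, preprint (2024).

\bibitem{cartan} H.~Cartan, \emph{Alg\`ebres d'Eilenberg-Mac Lane et homotopie}, S\'eminaire Henri Cartan 7 (1954--55).

\bibitem{lawson} T.~Lawson, \emph{A note on $H_\infty$ structures}, arXiv:1311.0796.

\bibitem{lin} T.~Y. Lin, \emph{Duality and Eilenberg-Mac Lane spectra}, Proc. Amer. Math. Soc. 56 (1976).

\bibitem{htt} J.~Lurie, \emph{Higher topos theory}, Ann. of Math. Studies 170, Princeton, 2009.

\bibitem{ha} J.~Lurie, \emph{Higher algebra}, 2017.

\bibitem{sag} J.~Lurie, \emph{Spectral algebraic geometry}, 2018.

\bibitem{ell2} J.~Lurie, \emph{Elliptic cohomology II: Orientations}, 2018.

\bibitem{mandell} M.~A. Mandell, \emph{$E_\infty$ algebras and $p$-adic homotopy theory}, Topology 40 (2001).

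\bibitem{mp} S.~A. Mitchell and S.~B. Priddy, \emph{Stable splittings derived from the Steinberg module}, Topology 22 (1983).

\bibitem{nakaoka} M.~Nakaoka, \emph{Cohomology mod $p$ of symmetric products of sp
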